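# The sharp Lieb–Oxford inequality on the line

Claude

*Autonomous unpublished manuscript*

## Abstract

The Lieb–Oxford inequality limits the energy that repelling particles can save by correlating their positions. Its best constant is conjectured to be that of the uniform electron gas. We consider particles on a line with the Riesz interaction $|x|^{-s}$, and prove the conjecture in the whole range $0<s<1$: the best constant is $-\zeta(s)$.

The proof uses the quantile function of the density to reduce the problem to a sharp inequality for alternating charges at arbitrary ordered points. We establish this inequality by a calibration in the half-plane. A sharp bound for the Coulomb interaction on the line follows as a limit.

**Key words:** Lieb–Oxford inequality; Riesz gas; Uniform electron gas; Quantile function; Calibration

## 1 Introduction

The repulsion energy of a system of electrons is usually lower than the electrostatic energy of its mean density, because the electrons avoid each other. The difference is called the *indirect energy*. Lieb [13] and Lieb and Oxford [14] bounded it from below by a local functional of the density, with a constant that does not depend on the number of electrons. This constant is built into widely used approximations of density functional theory, and its best value is therefore of practical interest.

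The inequality holds for the interaction $|x|^{-s}$ in $\mathbb R^d$ whenever $0<s<d$ (see [12, Section 5.3]). We write $c_{\rm LO}(s,d)$ for the best constant. Constant densities on large domains, which model the *uniform electron gas*, give a lower bound on it. In the Coulomb case this bound is conjectured to be sharp [9, 17, 20], and the same question arises for every pair $(s,d)$; see [3, 10].

For electrons in three dimensions the uniform gas gives $c_{\rm LO}(1,3)\ge1.4442$. The upper bound has come down from $1.68$ [14] to $1.58$ [11], and recently to just below $1.4508$ [18]. For general $(s,d)$, the best constants at fixed particle number are attained and strictly increasing [21], and their optimizers have compact support [4]. These results do not identify $c_{\rm LO}(s,d)$, and we know of no pair $(s,d)$ for which its value has been published.

The line is the natural test case, since there the least repulsion energy at a given density is known explicitly [2, 23]. One-dimensional bounds with non-sharp constants are proved in [7, 8]. The review [12] also points to a study of optimal one-dimensional bounds; as far as we know, this is unpublished work of Di Marino, which we have not seen. We address the following question:

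> *On the line, can any density save more energy than the uniform gas?*

We show that the answer is no, for every $0<s<1$. Section 1.1 fixes the setting, and Section 1.2 states the main result together with the discrete inequality behind it.

### 1.1 Setting of the indirect energy

Fix $0<s<1$. Let $P$ be a probability measure on $\mathbb R^N$, and assume that the sum of its $N$ marginals has a density $\rho\in L^{1+s}(\mathbb R)$. For a quantum state, $P$ is the distribution of the positions. The indirect energy is

$$
\mathcal E(P):=\int\sum_{j<k}\frac{dP}{|x_j-x_k|^s}-\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|^s}\,dx\,dx' .
$$

By definition, $c_{\rm LO}(s,1)$ is the least $c$ such that $\mathcal E(P)\ge-c\int\rho^{1+s}$ for all $N$ and all such $P$.

The uniform gas is represented by the floating crystal $x_j=j-t$, with $t$ uniform on $(0,1)$. Its density is the indicator function of $(0,N)$, and

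$$
\frac{\mathcal E(P)}N=\frac1N\int_0^N\Big(\sum_{1\le k\le h}k^{-s}-\frac{h^{1-s}}{1-s}\Big)dh\longrightarrow\zeta(s)<0\qquad(N\to\infty),\tag{1.1}
$$

where $\zeta$ is the Riemann zeta function. Hence $c_{\rm LO}(s,1)\ge-\zeta(s)$.

### 1.2 The sharp constant and the doubling inequality

**Theorem 1.1** (Sharp Lieb–Oxford inequality). *Let $0<s<1$. For every $N\ge1$ and every $P$ as above,*

$$
\mathcal E(P)\ge\zeta(s)\int_{\mathbb R}\rho^{1+s}.\tag{1.2}
$$

*Consequently $c_{\rm LO}(s,1)=-\zeta(s)$.*

We deduce Theorem 1.1 from a statement about finitely many points. For $x_1<\dots<x_n$, let

$$
\mathcal M(x_1,\dots,x_n):=\sum_{j<k}\frac{(-1)^{k-j-1}}{(x_k-x_j)^s}
$$

be the binding energy of alternating unit charges at these points.

**Theorem 1.2** (Doubling inequality). *Let $0<s<1$. For all $x_1<\dots<x_n$,*

$$
\mathcal M(x_1,x_3,x_5,\dots)+\mathcal M(x_2,x_4,x_6,\dots)\le2^{-s}\,\mathcal M(x_1,x_2,\dots,x_n).\tag{1.3}
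$$

The factor $2^{-s}$ is optimal, since for equispaced points the ratio of the two sides tends to $1$.

### 1.3 Discussion

- Convexity of $t\mapsto t^{-s}$ alone does not give (1.2). Jensen's inequality bounds both terms of the least indirect energy from above (Lemma 2.1), while (1.2) requires a lower bound on one of them. Theorem 1.2 supplies the missing comparison. It implies that doubling the density never decreases the Lieb–Oxford quotient (Corollary 5.1).
- To prove (1.3), we write its three energies as weighted Dirichlet integrals in the half-plane [1, 19]. For the lattice, the extension belonging to the right-hand side is a function of the other two. The same function provides a trial extension for arbitrary points. We estimate its energy by a null Lagrangian, as in the classical theory of fields of extremals [6], built from the translates and dilates of the lattice.
- By the strict monotonicity in [21], no state with finitely many particles gives equality in (1.2).
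- As $s\uparrow1$, the divergences on the two sides of (1.2) cancel. What remains is a sharp inequality for the Coulomb interaction (Corollary 5.2).

Our argument relies on the ordering of the particles. The conjecture in higher dimensions remains open.

Section 2 collects the facts we need about the quantile function and the extension. We prove Theorem 1.2 in Section 3 and Theorem 1.1 in Section 4. Section 5 contains the two corollaries. The boundary terms of the calibration are computed in the Appendix.

## 2 Preliminaries

### 2.1 Notation

- We set $p:=1+s$ and $\lambda:=2^{-s}$.
- We set $S(\theta):=\int_0^\theta\sin^s\phi\,d\phi$ and $I:=S(\pi)$.
- $\mathbb H$ is the open upper half-plane. Its points are $z=x+iy$ when the charges are arbitrary, and $Z=X+iY$ when they lie on $\mathbb Z$.
- Planar vectors are identified with complex numbers, $E=E^x+iE^y$. The symbols $\partial$ and $\bar\partial$ denote the Wirtinger derivatives.
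- $f\asymp g$ means that $f/g$ lies between two positive constants. Constants may depend on $s$ and on the points $x_j$.

### 2.2 Link between the density and its quantile function

Let $\xi(t):=\inf\{x:\int_{-\infty}^x\rho\ge t\}$ for $0<t<N$. This function is strictly increasing and maps Lebesgue measure on $(0,N)$ to $\rho\,dx$. Define

$$
F(h):=\int_0^{N-h}\big(\xi(t+h)-\xi(t)\big)^{-s}dt\quad(0<h<N),\qquad F(h):=0\quad(h\ge N).
$$

Passing to $\xi$ and applying Jensen's inequality to the gaps is a standard step in discrete-to-continuum limits for convex repulsion; see [5, 15, 16]. Part (iii) of the next lemma is the solution of the transport problem from [2, 23]. We include a short proof based on a decomposition of the kernel as in [7].

**Lemma 2.1** (Properties of $F$).

1. *(i) $F$ is non-increasing, and $\int_0^\infty F=\frac12\iint\rho(x)\rho(x')|x-x'|^{-s}$.*
2. *(ii) $h^sF(h)\le\int\rho^p$, and $h^sF(h)\to\int\rho^p$ as $h\downarrow0$.*
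3. *(iii) $\mathcal E(P)\ge\sum_{k\ge1}F(k)-\int_0^\infty F$. Equality holds for $x_j=\xi(j-t)$ with $t$ uniform on $(0,1)$.*

*Proof.* Part (i) follows from the definition.

For (ii), note that $\xi(t+h)-\xi(t)\ge\int_t^{t+h}1/\rho(\xi)$. Jensen's inequality gives

$$
h^s\big(\xi(t+h)-\xi(t)\big)^{-s}\le\frac1h\int_t^{t+h}\rho(\xi)^s,
$$

and integration in $t$ gives the bound. Since $\xi'=1/\rho(\xi)$ almost everywhere, Fatou's lemma gives the limit.

For (iii), let $n(a,b)$ be the number of particles in $(a,b)$, and let $m(a,b):=\int_a^b\rho$ be its mean. For $x\le x'$,

$$
(x'-x)^{-s}=sp\iint_{a<x,\ x'<b}(b-a)^{-s-2}\,da\,db .
$$

Hence

$$
\sum_{j<k}|x_j-x_k|^{-s}=sp\iint_{a<b}\sum_{k\ge1}\frac{(n(a,b)-k)_+}{(b-a)^{s+2}},\qquad F(k)=sp\iint_{a<b}\frac{(m(a,b)-k)_+}{(b-a)^{s+2}} .
$$

The inequality follows by convexity of $n\mapsto(n-k)_+$. The case of equality is immediate from the definition of $F$. ∎

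### 2.3 Extension to the half-plane

Let $\chi$ be a bounded step function that jumps by $-Ib_j$ at the points $x_j$. Either there are finitely many points, or $x_j=j\in\mathbb Z$. The Caffarelli–Silvestre extension [1] of $\chi$ and the field of the charges $b_j$ are

$$
u(z):=\frac1I\int_{\mathbb R}\frac{y^p\,\chi(x')}{|z-x'|^{p+1}}\,dx',\qquad E(z):=\sum_jb_j\,e(z-x_j),\qquad e(z):=\frac z{|z|^{p+1}} .
$$

The series converges absolutely. The substitution $\phi=\arg(z-x')$ gives

$$
\int_{-\infty}^0\frac{y^p\,dx'}{|z-x'|^{p+1}}=S(\arg z).\tag{2.1}
$$

Thus $u(z)$ is an average of $\chi$ against a positive kernel of mass one. By direct computation for one charge, and by superposition in general,

$$
du=y^s(E^x\,dy-E^y\,dx),\qquad\partial E=\frac{is}{4y}(E-\bar E).\tag{2.2}
$$

The second identity says that $\operatorname{curl}E=0$ and $\operatorname{div}(y^sE)=0$. In particular $\operatorname{div}(y^{-s}\nabla u)=0$.

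**Lemma 2.2** (Renormalized energy). *For finitely many charges, let $\mathbb H_\varepsilon:=\{z\in\mathbb H:|z-x_j|>\varepsilon\text{ for all }j\}$. Then*

$$
\int_{\mathbb H_\varepsilon}y^{-s}|\nabla u|^2=\frac Is\Big(\varepsilon^{-s}\sum_jb_j^2+\sum_{j\ne k}\frac{b_jb_k}{|x_j-x_k|^s}\Big)+O(\varepsilon).
$$

*Proof.* Let $V:=\sum_jb_j|z-x_j|^{-s}$. The integrand is $y^s|E|^2=-s^{-1}\operatorname{div}(y^sVE)$, and only the small half-circles contribute boundary terms. The flux of $y^sE$ out of the $j$-th half-disc is $Ib_j$. On its half-circle, $V=b_j\varepsilon^{-s}+\sum_{k\ne j}b_k|x_j-x_k|^{-s}+O(\varepsilon)$. ∎

### 2.4 Properties of the periodic configuration

Table 1 lists three patterns of charges on $\mathbb Z$. We denote their extensions by $u_a$ and their fields by $E_a$.

| $a$ | charge $b_j^a$ | boundary values of $u_a$ | weight $\sigma_a$ |
|---|---|---|---|
| 1 | $\cos(\pi j/2)$ | $-\frac I2\operatorname{sgn}\sin(\pi X/2)$ | $1$ |
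| 2 | $\sin(\pi j/2)$ | $\frac I2\operatorname{sgn}\cos(\pi X/2)$ | $1$ |
| 3 | $(-1)^j$ | $-\frac I2\operatorname{sgn}\sin(\pi X)$ | $-\lambda$ |

*Table 1. The three charge patterns.*

In this notation, (1.3) reads

$$
\sum_a\sigma_a\sum_{j\ne k}\frac{b_j^ab_k^a}{|x_j-x_k|^s}\ge0.\tag{2.3}
$$

We have $E_1(Z)=2^{-p}E_3(Z/2)$ and $E_2(Z)=E_1(Z-1)$. The shift $Z\mapsto Z+1$ turns $(u_1,u_2,u_3)$ into $(-u_2,u_1,-u_3)$, so it suffices to study the charge at $0$. Near $0$, the fields $E_1-e$, $E_2$ and $E_3-e$ are smooth, and the first and third vanish at $0$ by symmetry.

We put $\Phi_a:=E_a^y/Y$. The functions $E_a^x$ and $\Phi_a$ are smooth on $\mathbb C\setminus\mathbb Z$ and even in $Y$. Let $\mathbf u:=(u_1,u_2)$ and $\Sigma:=(-I/2,I/2)^2$. Let $R$, $R_1$ and $R_2$ be the distances from $Z$ to $\mathbb Z$, $2\mathbb Z$ and $2\mathbb Z+1$.

By Poisson summation and Jacobi's product formula, with $q=e^{-\pi^2/\tau}$ and some $C(\tau)>0$,

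$$
\vartheta(X,\tau):=\sum_j(-1)^je^{-\tau(X-j)^2}=C(\tau)\cos(\pi X)\prod_{n\ge1}\big(1+2q^{2n}\cos2\pi X+q^{4n}\big).\tag{2.4}
$$

Hence $\vartheta$ has the sign of $\cos\pi X$. All factors decrease on $(0,1/2)$, so by symmetry $-\vartheta_X$ has the sign of $\sin\pi X$.

**Lemma 2.3** (The map $\mathbf u$).

1. *(i) $J:=E_1^x\Phi_2-E_2^x\Phi_1>0$ on $\mathbb C\setminus\mathbb Z$, and $\gamma_0:=-E_2(0)>0$.*
2. *(ii) For $Y\ge1$, both $|\mathbf u|$ and the two singular values of $D\mathbf u$ are $\asymp Y^{s/2}e^{-\pi Y/2}$. Moreover, $|u_3|+|\nabla u_3|=o(|\mathbf u|)$ as $Y\to\infty$.*
3. *(iii) For $Y\le1$ and $a=1,2$, we have $I/2-|u_a|\asymp(Y/R_a)^p$.*
4. *(iv) $\mathbf u$ is a diffeomorphism from $\mathbb H/4\mathbb Z$ onto $\Sigma\setminus\{0\}$.*

*Proof.* (i) Writing $|Z-j|^{-p-1}$ as a mixture of Gaussians shows that $\Phi_3$ and $E_3^x$ are positive mixtures of $\vartheta$ and $-\vartheta_X$, respectively. Therefore $E_1^x$ and $\Phi_2$ have the sign of $\sin(\pi X/2)$, while $\Phi_1$ and $-E_2^x$ have the sign of $\cos(\pi X/2)$.

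(ii) The extension multiplies the frequency $k$ by $\varphi(|k|Y)$, where $\varphi(t)$ is a constant multiple of $t^{p/2}K_{p/2}(t)$. For $t\ge1$ we have $\varphi\asymp-\varphi'\asymp t^{s/2}e^{-t}$. The leading term of $u_1+iu_2$ is $\frac{2iI}\pi\varphi(\pi Y/2)e^{i\pi X/2}$. Its other frequencies, and all those of $u_3$, have modulus at least $\pi$. This proves (ii) for large $Y$.

For bounded $Y$, we use $\det D\mathbf u=Y^{2s+1}J>0$ and $\mathbf u\ne0$. To see the latter, note that $\partial_Yu_a=Y^sE_a^x$ and that $u_a\to0$ as $Y\to\infty$. So $u_1$ vanishes only for $X\in2\mathbb Z$, and $u_2$ only for $X\in2\mathbb Z+1$.

(iii) The kernel gives mass at least $c(Y/R_a)^p$ to each unit interval adjacent to the nearest jump of $u_a$. By (2.1), it gives mass at most $C(Y/R_a)^p$ to the complement of the interval of constancy that contains $X$.

(iv) By (i)–(iii), $\mathbf u$ is a proper local diffeomorphism into $\Sigma\setminus\{0\}$, hence a covering. The leading term in (ii) shows that its degree is one. ∎

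By Lemma 2.3(iv) we can define $\Psi:\Sigma\to\mathbb R$ by

$$
u_3=\Psi(\mathbf u),\qquad\Psi(0):=0 .
$$

The vector $\nu(Z):=\nabla\Psi(\mathbf u(Z))$ is the solution of

$$
E_3^x=\nu_1E_1^x+\nu_2E_2^x,\qquad\Phi_3=\nu_1\Phi_1+\nu_2\Phi_2.\tag{2.5}
$$

It extends continuously to $\mathbb R\setminus\mathbb Z$ by (i). It tends to $0$ as $Y\to\infty$ by (ii), so $\Psi\in C^1(\Sigma)$. Near $Z=0$, expansion of the fields and Cramer's rule give

$$
J=\gamma_0R^{-p-1}(1+O(R)),\qquad\nu=(1,0)+O(R).\tag{2.6}
$$

## 3 Proof of Theorem 1.2

The proof uses three facts about the periodic configuration, which we establish in Sections 3.1–3.3. They concern the $1$-periodic quantities

$$
G:=\sum_a\sigma_a\,E_a\otimes E_a,\qquad H:=\sum_a\sigma_aE_a^2=G_{11}-G_{22}+2iG_{12}.
$$

Section 3.4 applies them to arbitrary points.

### 3.1 Positivity of the stress potential

**Lemma 3.1** (Stress potential). *There is a smooth, $1$-periodic function $\Pi\ge0$ on $\mathbb H$ that vanishes on $\mathbb R\setminus\mathbb Z$ and satisfies*

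$$
\Pi_Y-i\Pi_X=Y^sH,\qquad\Delta\Pi=sY^{s-1}\operatorname{tr}G.\tag{3.1}
$$

*Moreover, $\Pi+|\nabla\Pi|=O(e^{-\pi Y})$ as $Y\to\infty$.*

*Proof.* **One pair of charges.** For real $j<k$, let $\theta_{jk}:=\arg(Z-k)-\arg(Z-j)$ be the angle under which $[j,k]$ is seen from $Z$. Put $\Pi_{jk}=\Pi_{kj}:=(k-j)^{-p}S(\theta_{jk})$. We have

$$
\sin\theta_{jk}=\frac{(k-j)Y}{|Z-j||Z-k|},\qquad(\partial_Y-i\partial_X)\theta_{jk}=\frac{k-j}{(\bar Z-j)(\bar Z-k)},
$$

and therefore

$$
(\partial_Y-i\partial_X)\Pi_{jk}=Y^s\,e(Z-j)\,e(Z-k).\tag{3.2}
$$

Let $D:=\{(r,v):v>0,\ v^2<r(1-r)\}$ be the half-disc over $[0,1]$. We claim that, for some $C_s>0$,

$$
\Pi_{j,j+n}=C_sY^p\int_D\frac{v^{s-1}\,dr\,dv}{\big(Y^2+(X-j-rn)^2+v^2n^2\big)^p}.\tag{3.3}
$$

For $n>0$, the right-hand side is $C_sn^{-p}$ times the integral of

$$
\Big(\frac{YY'}{Y^2+Y'^2+(X-X')^2}\Big)^p\,\frac{dX'\,dY'}{Y'^2}
$$

over the half-disc over $[j,j+n]$. This is a function of hyperbolic distance times hyperbolic area, so it is invariant under Möbius maps of $\mathbb H$. The map $Z\mapsto(Z-j-n)/(Z-j)$ sends the half-disc to the quadrant $X'<0$, and sends $Z$ to a point of argument $\theta_{j,j+n}$. Integration in $Y'$ then gives a constant times the integrand of (2.1). This proves (3.3) for $n>0$, and the case $n<0$ follows from $r\mapsto1-r$. We use (3.3) to define $\Pi_{jj}$. Then (3.2) holds for $j=k$ by continuity.

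**Summation.** For $n\in\mathbb Z$ and $\delta>0$, let

$$
\Pi_n:=\sum_{j\in\mathbb Z}\Pi_{j,j+n},\qquad\Pi^\delta:=\sum_{n\in\mathbb Z}(-1)^ne^{-\delta n^2}\big(\Pi_{2n}-\lambda\Pi_n\big).
$$

On $\mathbb R\setminus\mathbb Z$ we have $\Pi_0=0$, and $\Pi_n=I|n|^{-s}$ for $n\ne0$. Hence $\Pi^\delta=0$ there. By (3.2) and the convergence of $\sum_j|e(Z-j)|$, we have $Y^{-s}(\partial_Y-i\partial_X)\Pi^\delta\to H$ as $\delta\downarrow0$, locally uniformly on $\overline{\mathbb H}\setminus\mathbb Z$. So $\Pi^\delta$ converges to a function $\Pi$ with zero boundary values that satisfies the first identity in (3.1). The second identity follows from the first and (2.2).

**Decay.** Let a bar denote the mean over $X\in(0,1)$. By scaling, $\overline{\Pi_{2n}}(Y)=\lambda\overline{\Pi_n}(Y/2)$. With (3.2) this gives

$$
\overline\Pi(Y)=-\lambda\int_{Y/2}^Yt^s\int_0^1\operatorname{Re}E_3^2(X+it)\,dX\,dt\longrightarrow0\qquad(Y\to\infty).
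$$

Lemma 2.3(ii) gives $|\nabla\Pi|=O(e^{-\pi Y})$, and the same bound for $\Pi$ follows.

**Positivity.** The function

$$
T_n(r,v):=\sum_j\big(Y^2+(X-j-rn)^2+v^2n^2\big)^{-p}
$$

is $1$-periodic in $r$. Rescaling (3.3) and using $\lambda=2\cdot2^{-p}$, we obtain

$$
\Pi_{2n}-\lambda\Pi_n=2^{-p}C_sY^p\int_{\mathcal A}v^{s-1}T_n\,dr\,dv,
$$

where $\mathcal A$ is the half-disc over $[0,2]$ with the half-discs over $[0,1]$ and $[1,2]$ removed. After reducing $r$ modulo $1$, almost every point of $\mathcal A$ satisfies $0<r<1$ and $v^2\ge r(1-r)$. Since $t^{-p}$ is a positive mixture of the functions $e^{-\tau t}$, it suffices to show at such points that

$$
\Xi(X):=\sum_{j,n}(-1)^ne^{-\tau(X-j-rn)^2-(\tau v^2+\delta)n^2}\ge0\qquad\text{for all }\tau>0 .
$$

Put $\tau':=(\tau v^2+\delta)/(r(1-r))>\tau$. Then $\Xi$ is the convolution of a positive Gaussian with

$$
\sum_{j,n}(-1)^ne^{-\tau'[(X-j-rn)^2+r(1-r)n^2]}=\vartheta\big(X,(1-r)\tau'\big)\,\vartheta(X,r\tau').
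$$

The equality holds because the square bracket equals $(1-r)(X-j)^2+r(X-j-n)^2$. By (2.4), both factors have the sign of $\cos\pi X$. Thus $\Xi\ge0$, so $\Pi^\delta\ge0$ and $\Pi\ge0$. ∎

For $X\notin\mathbb Z$, (3.1) gives $pY^{-p}\Pi\to H(X)$ as $Y\downarrow0$. The fields are real on the axis, and we conclude that

$$
\lambda E_3^2\le E_1^2+E_2^2\qquad\text{on }\mathbb R\setminus\mathbb Z.\tag{3.4}
$$

### 3.2 The gradient of $\Psi$

**Lemma 3.2** (Gradient bound). *We have $\lambda|\nu|^2<1$ on $\mathbb H$. In particular, $\Psi$ is Lipschitz on $\Sigma$ and $G$ is positive definite on $\mathbb H$.*

*Proof.* **On the axis.** Fix $X_0\in(0,1)$ and $\nu=\nu(X_0)$. On the axis $\partial_XE_a=-p\Phi_a$, so by (2.5) the function $f:=E_3-\nu_1E_1-\nu_2E_2$ has a double zero at $X_0$. We insert $\Gamma(p)x^{-p}=\int_0^\infty w^se^{-wx}dw$ and sum the geometric series. For $0<X<1$ this gives

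$$
\Gamma(p)f(X)=\int_{\mathbb R}\frac{|w|^se^{wX}\,m(e^w)}{(1+e^w)(1+e^{2w})}\,dw,\qquad m(t):=1+t^2-(1+t)(\nu_1-\nu_2t).
$$

The double zero means that $m(e^w)$ is orthogonal to all affine functions of $w$, with respect to a positive weight. Since $m$ is quadratic and $m(-1)=2$, the function $m(e^w)$ changes sign at exactly two points $w_1<w_2$ and is positive outside $[w_1,w_2]$. In particular $\nu_1<1$ and $\nu_2>-1$.

Subtract from the convex function $w\mapsto e^{w(X-X_0)}$ its affine interpolant at $w_1$ and $w_2$. This does not change the integral, and it makes the integrand non-negative. Hence $f\ge0$ on $(0,1)$.

If $\nu_1\le0$, then $m(t)\ge1-t$ for $t>0$, and

$$
\Gamma(p)f(X_0)\ge\int_0^\infty w^s\,\frac{\tanh(w/2)\sinh(w(1-X_0))}{\cosh w}\,dw>0,
$$

which is impossible. So $\nu_1>0$. The reflection $X\mapsto1-X$ exchanges $E_1$ and $-E_2$ and fixes $E_3$, so also $\nu_2<0$.

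On $(0,1)$ we have $E_1>0>E_2$, and $E_1/|E_2|$ runs from $\infty$ to $0$. Thus $(E_1,E_2)$ is a positive multiple of $\nu$ at some point. At that point, $f\ge0$ and (3.4) give

$$
|\nu|\,(E_1^2+E_2^2)^{1/2}\le E_3\le\lambda^{-1/2}(E_1^2+E_2^2)^{1/2}.
$$

Hence $\lambda|\nu|^2\le1$ on $\mathbb R\setminus\mathbb Z$.

**In the interior.** The function $|\nu|$ is $1$-periodic. It tends to $1$ at the integers by (2.6), and to $0$ as $Y\to\infty$. It therefore suffices to show that it has no interior maximum.

Fix $Z_0\in\mathbb H$. The function $u_3-\nu(Z_0)\cdot\mathbf u$ is a non-constant analytic solution of $\Delta u=sY^{-1}u_Y$ with a critical point at $Z_0$. Its first non-constant Taylor term is a harmonic polynomial of degree $k\ge2$. So the critical point is isolated and has index $1-k\ne0$. It persists when $\nu(Z_0)$ is replaced by any nearby vector. This means that the range of $\nu$ contains a neighbourhood of $\nu(Z_0)$, and $Z_0$ is not a maximum point.

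Finally, $G\ge(1-\lambda|\nu|^2)(E_1\otimes E_1+E_2\otimes E_2)$, which is positive definite since $J>0$. ∎

### 3.3 The Legendre condition

Let $B:=Y^p\operatorname{tr}G-p\Pi$. By (3.1),

$$
B_Y=Y^{p+1}\Big(2p\sum_a\sigma_a\Phi_a^2+Y^{-1}\partial_Y\operatorname{tr}G\Big).
$$

The bracket is smooth off $\mathbb Z$, because $\operatorname{tr}G$ is even in $Y$. Near $0$ we have

$$
\sum_a\sigma_a\Phi_a^2=(1-\lambda)R^{-2p-2}+O(R^{-p-1}),\qquad\operatorname{tr}G=(1-\lambda)R^{-2p}+R^{-p-1}g_1+g_2,
$$

where $g_1,g_2$ are smooth and even in $Y$, and $g_1=O(R^2)$. The leading terms in the bracket cancel, and the rest is $O(R^{-p-1})$. Integrating from $Y=0$, we obtain

$$
|B|\le CY\,(Y/R)^{p+1}\qquad\text{for }Y\le1.\tag{3.5}
$$

The next lemma makes the calibration work. Its proof is a weighted version of the Bochner computation for harmonic maps between surfaces [22].

**Lemma 3.3** (Legendre condition). *On $\mathbb H$ we have $|B|\le2Y^p\sqrt{\det G}$.*

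*Proof.* Let $Q_\pm:=B\pm2Y^p\sqrt{\det G}$. These functions are smooth and $1$-periodic, and $Q_-\le B\le Q_+$. Moreover, $B\to0$ uniformly as $Y\to0$ and as $Y\to\infty$. If the lemma fails, then $Q_-$ has a positive maximum or $Q_+$ has a negative minimum at some $Z_0\in\mathbb H$.

**Removing the third field.** The form $\sum_a\sigma_at_a^2$ has signature $(2,1)$. By Lemma 3.2 it is positive definite on the plane spanned by $(E_a^x(Z_0))_a$ and $(E_a^y(Z_0))_a$. So there are real linear combinations $\hat E_1,\hat E_2,\hat E_3$ of the $E_a$, with constant coefficients, such that

$$
G=\hat G-\hat E_3\otimes\hat E_3,\qquad\hat G:=\hat E_1\otimes\hat E_1+\hat E_2\otimes\hat E_2,\qquad\hat E_3(Z_0)=0 .
$$

Let $\hat Q_\pm:=Y^p\big(\operatorname{tr}\hat G\pm2\sqrt{\det\hat G}\big)-p\Pi$, and let $M$ be the value of $\sqrt{\det\hat G}\,\hat G^{-1}$ at $Z_0$. Then

$$
Q_\pm=\hat Q_\pm-Y^p\big(|\hat E_3|^2\pm\hat E_3\cdot M\hat E_3\big)+O(|Z-Z_0|^3).
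$$

By (2.2), $\hat E_3=c\,\overline{(Z-Z_0)}+O(|Z-Z_0|^2)$ for some $c\in\mathbb C$. The Laplacian of the bracket at $Z_0$ is therefore $2|c|^2(2\pm\operatorname{tr}M)$. Since $M$ is positive definite with determinant one, $\operatorname{tr}M\ge2$. Thus $Q_\pm$ and $\hat Q_\pm$ have the same value and gradient at $Z_0$, and

$$
\Delta Q_-\ge\Delta\hat Q_-,\qquad\Delta Q_+\le\Delta\hat Q_+\qquad\text{at }Z_0.\tag{3.6}
$$

**The Laplacian at a critical point.** Put $f_\pm:=Y^{p/2}(\hat E_1\pm i\hat E_2)$. After changing the sign of $\hat E_2$ if necessary, we have $|f_+|>|f_-|$ and $\hat Q_\pm=|f_\pm|^2-p\Pi$ near $Z_0$.

Let $(f,h)$ be either $(f_+,f_-)$ or $(f_-,f_+)$, and write $\hat Q:=|f|^2-p\Pi$. From (2.2) and (3.1),

$$
\partial f=-\frac i{4Y}(f+s\bar h),\qquad\partial h=-\frac i{4Y}(h+s\bar f),\qquad\bar\partial\Pi=\frac{i\,fh}{2Y}+O(|Z-Z_0|^2).
$$

Set $\psi:=\bar\partial f+\frac i{4Y}f$. Using $\partial Y=-i/2$, the first two equations give

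$$
\partial\psi=-\frac i{4Y}\psi+\frac{s^2-4}{16Y^2}f,\qquad\partial\Big(\frac{i\,fh}{2Y}\Big)=\frac s{8Y^2}\big(|f|^2+|h|^2\big).
$$

At $Z_0$ we therefore have

$$
\bar\partial\hat Q=\bar f\psi-\frac{i(2+s)}{4Y}fh,\qquad\partial\bar\partial\hat Q=|\psi|^2-\frac{2+s}{16Y^2}\big(2|f|^2+s|h|^2\big).
$$

If $Z_0$ is a critical point of $\hat Q$ and $f(Z_0)\ne0$, then $|\psi|=\frac{2+s}{4Y}|h|$ there, and so

$$
\Delta\hat Q=\frac{2+s}{2Y^2}\big(|h|^2-|f|^2\big)\qquad\text{at }Z_0.\tag{3.7}
$$

**Conclusion.** At a positive maximum of $Q_-$ we have $|f_-|^2=Q_-+p\Pi>0$, because $\Pi\ge0$. Then (3.6) and (3.7) give $\Delta Q_->0$, a contradiction. At a minimum of $Q_+$ we have $|f_+|>|f_-|\ge0$. Then (3.6) and (3.7) give $\Delta Q_+<0$, again a contradiction. ∎

### 3.4 The calibration

Let $x_1<\dots<x_n$ be arbitrary. We may assume that $n$ is a multiple of $4$. Otherwise we append up to three points and send them to infinity, far from each other.

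Put $x_0:=-\infty$ and $x_{n+1}:=\infty$. Let $U_a$ be the extension of the step function whose value on $(x_j,x_{j+1})$ is the value of $u_a$ on $(j,j+1)$. Its charges are $b_1^a,\dots,b_n^a$. The map $\mathbf U:=(U_1,U_2)$ sends $\mathbb H$ into $\Sigma$.

We use $W:=\Psi(\mathbf U)$ as a trial function for $U_3$, and set

$$
\mathcal L:=|\nabla U_1|^2+|\nabla U_2|^2-\lambda|\nabla W|^2 .
$$

By Lemma 3.2, $\mathcal L\ge0$. Since $\Psi$ is Lipschitz, it extends continuously to the corners of $\Sigma$. Hence $W$ is bounded and has the same boundary values as $U_3$.

**Comparison of $W$ with $U_3$.** We have $|\nabla W|^2\ge|\nabla U_3|^2+2\nabla U_3\cdot\nabla(W-U_3)$. We integrate the last term by parts with the weight $y^{-s}$. The real axis and infinity contribute nothing. On the small half-circles, $y^{-s}\partial_rU_3$ is bounded, because $e$ is radial. Thus

$$
\sum_a\sigma_a\int_{\mathbb H_\varepsilon}y^{-s}|\nabla U_a|^2\ge\int_{\mathbb H_\varepsilon}y^{-s}\mathcal L-C\varepsilon.\tag{3.8}
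$$

**The null Lagrangian.** On $\{\mathbf U\ne0\}$ we define $Z=X+iY:=\mathbf u^{-1}(\mathbf U(z))\in\mathbb H/4\mathbb Z$. Let $K$ be the Jacobian matrix of $z\mapsto Z$. Then $\mathcal L=\operatorname{tr}(K^{\mathsf T}gK)$, where $g:=\sum_a\sigma_a\nabla u_a\otimes\nabla u_a$ is evaluated at $Z$. By (2.2), $g$ is $Y^{2s}$ times the cofactor matrix of $G$. So (3.1) reads

$$
Y^s\Pi_X=2g_{12},\qquad Y^s\Pi_Y=g_{22}-g_{11},\qquad Y^p\Delta\Pi=s\operatorname{tr}g.\tag{3.9}
$$

Put $\beta:=Y^{s-1}B=\operatorname{tr}g-pY^{s-1}\Pi$. By Lemma 3.3, $|\beta|\le2\sqrt{\det g}$. Since $g$ is positive definite, it follows that

$$
\mathcal Q(L):=\operatorname{tr}(L^{\mathsf T}gL)-\beta\det L\ge0\qquad\text{for all }L\in\mathbb R^{2\times2}.
$$

Define the one-forms

$$
\omega:=\frac1s\Big(pY^s\Pi\,dX+Y^p(\Pi_X\,dY-\Pi_Y\,dX)\Big),\qquad\alpha:=y^{-s}\omega-y^{-p}\,Y^p\Pi\,dx .
$$

From (3.9) we obtain $d\omega=\beta\,dX\wedge dY$ and

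$$
s\omega=Y\big((2g_{11}-\beta)\,dX+2g_{12}\,dY\big),\qquad d(Y^p\Pi)=Y\big(2g_{12}\,dX+(2g_{22}-\beta)\,dY\big).\tag{3.10}
$$

Also $pY^p\Pi=Y^2(\operatorname{tr}g-\beta)$. With $\kappa:=Y/y$, these identities give

$$
\begin{aligned}
d\alpha&=y^{-s}\Big(\beta\det K+\kappa\big(2\operatorname{tr}(gK)-\beta\operatorname{tr}K\big)-\kappa^2(\operatorname{tr}g-\beta)\Big)\,dx\wedge dy\\
&=y^{-s}\big(\mathcal L-\mathcal Q(K-\kappa\,\mathrm{Id})\big)\,dx\wedge dy\ \le\ y^{-s}\mathcal L\,dx\wedge dy .
\end{aligned}\tag{3.11}
$$

By Stokes' theorem, $\int y^{-s}\mathcal L$ is bounded from below by boundary terms. Lemma A.1 evaluates them, with the result

$$
\int_{\mathbb H_\varepsilon}y^{-s}\mathcal L\ge\frac Is\,n(1-\lambda)\,\varepsilon^{-s}-C\varepsilon^{1-s}.\tag{3.12}
$$

We insert (3.12) and Lemma 2.2 into (3.8). Since $\sum_a\sigma_a(b_j^a)^2=1-\lambda$, the terms of order $\varepsilon^{-s}$ cancel. Letting $\varepsilon\downarrow0$ gives (2.3). This proves Theorem 1.2. ∎

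## 4 Proof of Theorem 1.1

Let

$$
A(h):=\sum_{k\ge1}(-1)^{k-1}F(kh),\qquad a(h):=h^sA(h).
$$

We apply (1.3) to the points $\xi(t+jh)$ with $j\ge0$ and $t+jh<N$, and integrate over $t\in(0,h)$. This gives $A(2h)\le2^{-s}A(h)$, that is,

$$
a(2h)\le a(h).\tag{4.1}
$$

Since $F$ is non-increasing, $A(h)$ lies between any two consecutive partial sums of its series. By Lemma 2.1(ii), $h^sF(kh)\to k^{-s}\int\rho^p$ for each $k$. Hence

$$
\lim_{h\downarrow0}a(h)=\eta(s)\int\rho^p,\qquad\eta(s):=\sum_{k\ge1}\frac{(-1)^{k-1}}{k^s}=(1-2^{1-s})\zeta(s).\tag{4.2}
$$

Iterating (4.1), we obtain $a(h)\le\eta(s)\int\rho^p$ for every $h>0$.

The Riemann sums $\mathcal R(h):=h\sum_{k\ge1}F(kh)$ satisfy $\mathcal R(h)-\mathcal R(2h)=hA(h)$. They converge to $\int_0^\infty F$ as $h\downarrow0$, because $F$ is monotone and integrable. Therefore

$$
\int_0^\infty F-\sum_{k\ge1}F(k)=\sum_{l\ge1}2^{-l(1-s)}a(2^{-l})\le\frac{\eta(s)}{2^{1-s}-1}\int\rho^p=-\zeta(s)\int\rho^p.\tag{4.3}
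$$

Together with Lemma 2.1(iii), this proves (1.2). The constant is optimal by (1.1). ∎

## 5 Further results and applications

### 5.1 Monotone approach to the uniform gas

Let $\mathcal E_{\min}(\rho)$ be the least indirect energy among all $P$ with density $\rho$. Every density profile gives an optimizing sequence for (1.2) when its mass is repeatedly doubled.

**Corollary 5.1** (Doubling the density). *Let $0<s<1$, and let $0\le\rho\in L^p(\mathbb R)$ have positive integer mass. Then $\mathcal E_{\min}(2^m\rho)\big/\int(2^m\rho)^p$ is non-increasing in $m\in\mathbb N$ and converges to $\zeta(s)$.*

*Proof.* Replacing $\rho$ by $2^m\rho$ replaces $F(h)$ by $2^mF(2^{-m}h)$. By Lemma 2.1(iii) and the identity in (4.3),

$$
2^{-mp}\,\mathcal E_{\min}(2^m\rho)=-\sum_{l\ge1}2^{-l(1-s)}a(2^{-l-m}).
$$

The claim follows from (4.1), (4.2) and monotone convergence. ∎

### 5.2 The Coulomb case $s=1$

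For $s=1$ the electrostatic energy of a density on the line diverges logarithmically. For bounded $\rho$ with compact support, its finite part is

$$
\mathcal D(\rho):=\lim_{\varepsilon\downarrow0}\Big(\frac12\iint_{|x-x'|>\varepsilon}\frac{\rho(x)\rho(x')}{|x-x'|}\,dx\,dx'+\log\varepsilon\int\rho^2\Big)\in[-\infty,\infty).
$$

**Corollary 5.2** (Sharp Coulomb bound). *If the density $\rho$ of $P$ is bounded and has compact support, then*

$$
\int\sum_{j<k}\frac{dP}{|x_j-x_k|}\ge\mathcal D(\rho)+\int\rho^2\,(\log\rho+\gamma),
$$

*where $\gamma$ is Euler's constant. No larger constant can replace $\gamma$.*

*Proof.* Let $c(r):=\int\rho(x)\rho(x+r)\,dx\le c(0)$. Then

$$
\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|^s}=\frac1{1-s}\int\rho^2+\int_0^\infty\frac{c(r)-c(0)\mathbf 1_{\{r<1\}}}{r^s}\,dr .
$$

As $s\uparrow1$, the last integral tends to $\mathcal D(\rho)$, and the repulsion energy tends to its value at $s=1$. Both limits follow by monotone convergence at distances below $1$ and dominated convergence at distances above $1$. Since $\zeta(s)=(s-1)^{-1}+\gamma+o(1)$,

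$$
\frac1{1-s}\int\rho^2+\zeta(s)\int\rho^{1+s}\longrightarrow\int\rho^2(\log\rho+\gamma).
$$

The inequality now follows from (1.2). For the floating crystal, the repulsion energy is $N\sum_{k\le N}k^{-1}-N$, and $\mathcal D(\rho)=N\log N-N$. Their difference is $(\gamma+o(1))N$, so $\gamma$ is optimal. ∎

## Appendix A Technical steps

**Lemma A.1** (Boundary terms of the calibration). *In the setting of Section 3.4, (3.12) holds for all small $\varepsilon$.*

*Proof.* **The form $\alpha$ for $Y\le1$.** By (2.2), $E_2^x\,du_1-E_1^x\,du_2=Y^pJ\,dX$. So the first identity in (3.10) becomes

$$
s\omega=-2Y^{p+1}\sum_a\sigma_a\Phi_a\,du_a-\frac B{YJ}\big(E_2^x\,du_1-E_1^x\,du_2\big).
$$

We insert $du_3=\nu\cdot d\mathbf u$ and $p\Pi=Y^p\operatorname{tr}G-B$, and use (2.6) and (3.5). For $Z=Re^{i\Theta}$ near $0$, this gives

$$
\begin{aligned}
\omega&=-\frac{2(1-\lambda)}s\sin^{p+1}\Theta\,\big((1+O(R))\,du_1+O(R)\,du_2\big),\\
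Y^p\Pi&=\frac{1-\lambda}p\sin^{2p}\Theta\,(1+O(R)).
\end{aligned}\tag{A.1}
$$

Away from the integers, the coefficients of $\omega$ in $du_1,du_2$ are $O(Y^{p+1})$, and $Y^p\Pi=O(Y^{2p})$. Let $d_*(\mathbf u)$ be the distance from $\mathbf u$ to the nearest corner of $\Sigma$. With Lemma 2.3(iii) we obtain

$$
|\omega|\le C|d\mathbf u|,\qquad Y^p\Pi\le C\,d_*(\mathbf u)^2\qquad\text{for }Y\le1.\tag{A.2}
$$

**The zeros of $\mathbf U$.** Let $\mathcal O:=\{z\in\mathbb H_\varepsilon:|z|<\Lambda,\ y>y_0\}$, with $\Lambda$ large and $y_0\ll\varepsilon$. On $\partial\mathcal O$ the map $\mathbf U$ is close to $\partial\Sigma$, so $Y\le1$ there.

Take a smooth cut-off $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_T:=\chi(Y/T)$, extended by zero where $\mathbf U=0$. By (3.11) and $\mathcal L\ge0$,

$$
\int_{\mathcal O}y^{-s}\mathcal L\ge\int_{\partial\mathcal O}\alpha-\int_{\mathcal O}d\chi_T\wedge\alpha .
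$$

For $Y\ge1$, Lemmas 2.3(ii) and 3.1 give $|K|\le C|\nabla\mathbf U|/|\mathbf U|$ and $Y^p(\Pi+|\nabla\Pi|)\le CY|\mathbf U|^2$. So $d\chi_T\wedge\alpha$ is bounded on $\mathcal O$, uniformly in $T$. It is supported in $\{T\le Y\le2T\}$, and hence its integral tends to $0$ as $T\to\infty$. It remains to evaluate $\int_{\partial\mathcal O}\alpha$.

**The axis and infinity.** On the segments $y=y_0$, both $\partial_x\mathbf U$ and $d_*(\mathbf U)$ are $O(y_0^p)$ for fixed $\varepsilon$. By (A.2), their contribution vanishes as $y_0\downarrow0$.

Since $4$ divides $n$, the boundary values of $\mathbf U$ at $\pm\infty$ agree. So on $|z|=\Lambda$ we have $d_*(\mathbf U)\le Cy^p\Lambda^{-p-1}$, and also $|\nabla\mathbf U|\le Cy^s\Lambda^{-p}$. By (A.2), this arc contributes $O(\Lambda^{-s})$.

**The small half-circles.** By the shift symmetry it suffices to treat $x_j$ with $j$ divisible by $4$. Write $z=x_j+\varepsilon e^{i\theta}$. Near $x_j$,

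$$
U_1=S(\theta)-I/2+O(y^p),\qquad U_2=I/2+O(y^p),
$$

and the gradients of the two remainders are $O(y^s)$. Lemma 2.3(iii) gives $Y/R_1\ge c\sin\theta$ and $Y/R_2\le Cy$. Hence $Y\le Cy$ and $R_1\le C\varepsilon$. Since $U_2>0$, the even integer nearest to $Z$ is $0$ modulo $4$. We may thus write $Z=Re^{i\Theta}$ with $R=O(\varepsilon)$.

Comparing $U_1$ with $u_1=S(\Theta)-I/2+O(Y^p)$, we find $S(\Theta)-S(\theta)=O(\varepsilon^p\sin^p\theta)$. Therefore $\sin\Theta=(1+O(\varepsilon))\sin\theta$. Along the half-circle we also have

$$
dU_1=(1+O(\varepsilon))\sin^s\theta\,d\theta,\qquad dU_2=O(\varepsilon)\sin^s\theta\,d\theta,\qquad dx=-\varepsilon\sin\theta\,d\theta .
$$

By (A.1),

$$
\alpha=-(1-\lambda)\,\varepsilon^{-s}\Big(\frac2s-\frac1p+O(\varepsilon)\Big)\sin^{p+1}\theta\,d\theta .
$$

As part of $\partial\mathcal O$, the half-circle is traversed from $\theta=\pi$ to $\theta=0$. We have $\frac2s-\frac1p=\frac{p+1}{sp}$ and $\int_0^\pi\sin^{p+1}=\frac p{p+1}I$. So each of the $n$ charges contributes $(1-\lambda)\frac Is\varepsilon^{-s}+O(\varepsilon^{1-s})$. Letting $y_0\downarrow0$ and then $\Lambda\to\infty$ gives (3.12). ∎
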